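\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\epsilon}
\newcommand{\n}{{\bf n}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cG}{{\cal G}}
\newcommand{\sG}{{\sf G}}
\newcommand{\sC}{{\sf C}}

\begin{document}
\title{\bf KAM tori for the Fermi--Pasta--Ulam chain in the KdV regime, uniformly in the number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
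\maketitle

\noindent
{\bf Abstract.}
We prove a KAM theorem for periodic Fermi--Pasta--Ulam chains with $N$ particles which is valid, as $N\to\infty$, for long waves of specific energy $CN^{-4}$, with no smallness assumption on $C$. It has two parts: (1) most finite gap tori of the limiting pair of KdV equations persist as exact invariant tori of the chain, on which the energy stays in the low modes for all times, and (2) a typical long wave with a Gevrey profile is $\exp(-N^b)$-close to such a torus, of dimension of order $N^a$, where $a,b>0$.

\tableofcontents

\section{Introduction}
In this paper we construct quasi-periodic solutions of the Fermi--Pasta--Ulam (FPU) chain
\begin{equation}\label{fpu}
\partial_t^2y_j=V'(y_{j+1})-2V'(y_j)+V'(y_{j-1}),\qquad j\in\Z/N\Z,\qquad \sum_jy_j=0,
\end{equation}
for arbitrarily large $N$, in the regime where the chain is approximated by the Korteweg--de Vries (KdV) equation. Here $y_j$ is the elongation of the $j$th spring. The potential $V$ is independent of $N$, real analytic near $0$, and
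$$V(y)=\tfrac12y^2+\tfrac\alpha3y^3+O(y^4),\qquad \alpha\ne0 .$$
This includes the $\alpha$-model and the $\alpha+\beta$-model. The statements require suitable coordinates. Let
$$\cZ:=(\Z/2N\Z)\setminus\{0,N\},\qquad [k]:={\rm dist}(k,N\Z),\qquad \lambda_k:=2N\sin\frac{\pi k}N,\qquad \eta:=\frac1{24N^2},$$
so that $4[k]\le|\lambda_k|\le2\pi[k]$. With $\hat y_k=N^{-1}\sum_jy_je^{-2\pi\ii jk/N}$, set
$$u_k:=-2\alpha N^2\Big(\hat y_k+\frac N{\ii\lambda_k}\,\partial_t\hat y_k\Big),\quad k\in\cZ,\qquad \tau:=-\frac{\eta\, t}N .$$
Real states are those with $u_{-k}=\overline{u_k}$. Equation \eqref{fpu} becomes $\partial_\tau u=X(u)$, where
\begin{equation}\label{X}
X_k(u)=\ii\lambda_k\Big(-\eta^{-1}u_k+\sum_{n\ge2}\alpha_n\eta^{n-2}\sum_{k_1+\dots+k_n\equiv k}u_{k_1}\cdots u_{k_n}\Big).
\end{equation}
The $\alpha_n$ are real, $\alpha_2=3$, and $|\alpha_n|\le C^n$. Throughout, $\equiv$ denotes congruence modulo $N$, $\|\cdot\|$ the $\ell^1$-norm, and $\|\cdot\|_2$ the $\ell^2$-norm. The harmonic energy per particle of the $k$th Fourier mode is
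$${\cal E}_k=(4\alpha)^{-2}N^{-4}\big(|u_k|^2+|u_{k+N}|^2\big).$$
By a {\em KAM torus of dimension $n$} we mean the image of a smooth immersion $U$ of $\T^n=(\R/2\pi\Z)^n$ into the real states which satisfies $\varpi\cdot\partial_\varphi U=X(U)$, with rationally independent frequencies $\varpi\in\R^n$.

A long wave is described by a pair $v=(v^+,v^-)$ of real functions on $\R/\Z$ with zero mean. We identify functions with their sequences of Fourier coefficients and define the state $\iota v$ by
$$(\iota v)_n:=v_n^+,\qquad (\iota v)_{N-n}:=v^-_n,\qquad 0<|n|<N/2,$$
all other components being zero. Up to the truncation, this means $y_j=-(4\alpha N^2)^{-1}(v^+(j/N)+v^-(-j/N))$. Formally, and up to a fast translation, $v^+$ and $v^-$ evolve by the KdV equation
\begin{equation}\label{kdv}
\partial_\tau q=-\partial_x^3q+6q\partial_xq .
\end{equation}
We denote by $\Phi$ the Birkhoff map of \eqref{kdv}, by $\Psi$ its inverse, and by $I_n$ and $\omega_n$ the KdV actions and frequencies (see Appendix \ref{appA}). All of them are applied to pairs componentwise. The pairs having the same actions as $v$ form a torus ${\rm Iso}(v)$.

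\begin{theorem}\label{thm1}
Let $0<\theta<1$, let $J^+,J^-\subset\N$ be finite and not both empty, and let $\Xi\subset\R_{>0}^{J^+}\times\R_{>0}^{J^-}$ be compact. There exist constants $C,c>0$ and sets $\Xi_N\subset\Xi$ with
$$\lim_{N\to\infty}{\rm meas}(\Xi\setminus\Xi_N)=0$$
such that the following holds. If the nonzero actions of a finite gap pair $v$ are given by a point of $\Xi_N$, then the chain with $N$ particles has a KAM torus $\mathfrak T$ of dimension $|J^+|+|J^-|$ with these properties.
\begin{description}
\item[(T1)] The Hausdorff distance in $\ell^1$ between $\mathfrak T$ and $\iota\,{\rm Iso}(v)$ is at most $N^{-1/30}$. The frequencies of $\mathfrak T$ differ from $-2\pi n/\eta+\omega_n(v^\pm)$, $n\in J^\pm$, by at most $N^{-1/30}$.
\item[(T2)] Every solution on $\mathfrak T$ satisfies ${\cal E}_k(t)\le CN^{-4}e^{-c[k]^\theta}$ for all $k$ and all $t\in\R$.
\item[(T3)] All Lyapunov exponents of \eqref{fpu} on $\mathfrak T$ vanish.
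\end{description}
\end{theorem}

A given profile has in general infinitely many open gaps. If the dimension of the tori is allowed to grow with $N$, they come much closer to a typical profile than (T1) indicates. Let $\sigma,\nu>0$, let $\bar v$ be any real pair with $\bar v_n^\pm=O(e^{-\sigma n^\theta})$, and let $\PP$ be the law of the real pair
\begin{equation}\label{gauss}
v_n^\pm=\bar v_n^\pm+\nu e^{-\sigma n^\theta}g_n^\pm,\qquad n\ge1,
\end{equation}
where the $g^\pm_n$ are independent standard complex Gaussian variables.

\begin{theorem}\label{thm2}
For every $0<\theta<1$ there is $a>0$ with the following property. Given $V$, $\PP$ and $\varepsilon>0$, there are $C,c,N_0>0$ such that for each $N\ge N_0$, with probability at least $1-\varepsilon$, the chain has a KAM torus $\mathfrak T$ of dimension $2\lfloor N^a\rfloor$ which satisfies {\rm (T1)--(T3)} with $J^\pm=\{1,\dots,\lfloor N^a\rfloor\}$, and in addition:
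\begin{description}
\item[(T4)] With $b=a\theta/2$, the distance from $\iota v$ to $\mathfrak T$ is at most $\exp(-N^b)$. The solution with initial datum $\iota v$ obeys the same bound for $|t|\le\exp(N^b)$.
\end{description}
\end{theorem}

\noindent
{\em Applications:} Two explanations of the recurrence observed in \cite{FPU} were proposed in the sixties, one based on the KdV equation \cite{ZK} and one on KAM theory \cite{IC}. The theorems above join them: the KdV tori are shadows of exact invariant tori of the chain, on which recurrence and lack of equipartition last forever. Since finite gap pairs are dense, Theorem \ref{thm1} and a diagonal argument show that for {\em every} smooth pair $v$, for instance a sine wave of any amplitude, there are KAM tori $\mathfrak T_N$ whose Hausdorff distance from $\iota\,{\rm Iso}(v)$ tends to zero.

\medskip\noindent
{\em Outline of the construction:} We start from an idea of Kappeler and Montalto \cite{KM}, which builds on work of Kuksin \cite{K}. Near a finite gap potential $q$ they replace $\Psi$ by its linearization in the normal variables, $q+\sum z_nW_n$, where the $W_n$ are derivatives of squared Floquet solutions. They show that this map is pseudodifferential, with the Fourier transform as principal part. Thus the high normal modes are governed by a symbolic expansion, and such an expansion can be recomputed for a different dispersion relation. We keep the $W_n$ of KdV for $[k]\le N^{1/10}$. In the rest of the Brillouin zone we replace them by a second order expansion with lattice symbols. In the resulting coordinates, \eqref{X} is a small perturbation of a normal form. Since we use reversibility, the symplectic corrector of \cite{K}, \cite{KM} is not needed.

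We then run a KAM iteration whose smallness condition allows for $N^a$ tangential frequencies. It uses Arnold's scheme \cite{A} in the reversible setting of \cite{Mo}, the shrinking of the normal domain from \cite{P2}, and weighted Fourier truncations in the spirit of \cite{P1}, \cite{Bo}. The number of second order Melnikov conditions which can fail does not grow with the number of normal modes, because the dispersion relation is curved. For Theorem \ref{thm2} we also extend the expansion of the KdV frequencies in \cite[Lemma C.7]{KM} to all smooth potentials and prove that it is nondegenerate.

\medskip\noindent
{\em Comments:} For fixed $N$, KAM theory applies near the equilibrium by work of Nishida \cite{Ni}, Rink \cite{R1}, \cite{R2}, and Henrici and Kappeler \cite{HK}. These results give no control of the admissible energy as $N$ grows. Whether KAM theory reaches the FPU regime for long chains has been a long-standing question, see \cite[Section 5.5]{Ga} and the survey \cite{BCM}. In the KdV regime, localization of the energy was proved for times of order $N^3$ in \cite{BP} and, for small profiles, of order $N^4$ in \cite{BM}. Further finite time results are in \cite{SW}, \cite{BP2}, \cite{HJ}, \cite{KL}. The integrable Toda chain is treated in \cite{BKP}. The closest result for all times is that of Friesecke and Mikikits-Leitner \cite{FM}, who continued the one gap solutions of KdV to travelling waves of the lattice. No small divisors occur there. Tori with several frequencies were computed by formal series in \cite{CEB}. To our knowledge, their existence in this regime had not been proved for any nonintegrable chain. The KAM theorems for KdV in \cite{K}, \cite{KP}, \cite{BKM} do not apply, since \eqref{X} is a singular perturbation of \eqref{kdv}, of order higher than three.

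The tori constructed here are not of maximal dimension. We do not claim that they fill a set of positive Liouville measure, or that $\iota v$ itself lies on one of them.

\medskip\noindent
{\em Organization:} The coordinates are constructed in Section \ref{sec2}. Section \ref{sec3} contains the iteration and Section \ref{sec4} the measure estimates. The theorems are deduced in Section \ref{sec5}. Appendix \ref{appA} states the results on KdV which we quote, and Appendix \ref{appB} treats the KdV frequencies.

\section{The map $\Psi_N$}\label{sec2}
Fix $R>0$, put $w(t):=\sigma t^\theta/5$, and let $\cK$ be the set of real pairs with $|z_n^\pm|\le Re^{-w(|n|)}$. It is compact in every Sobolev space. From now on $N$ is large, and constants are independent of $N$ and of the set $S$ below. Put
$$B:=N^{1/100},\qquad M:=N^{1/10}.$$
Through $\iota$ we identify the indices with $[k]\le M$ with indices of pairs. We write $e_k$ for the standard basis vectors and $\Pi_m$ for the projection onto the modes $[k]\le m$.

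Let $S_+\subset\{1,\dots,N-1\}$ consist of indices with $[k]\le d$, where $d\le N^{1/1000}$. Put $S:=S_+\cup(-S_+)$ and $S^\bot:=\cZ\setminus S$, and write $z=(z_S,z_\bot)\in\C^\cZ$. In this section $z_S$ ranges over the elements supported in $S$ of a small, fixed complex neighbourhood of $\cK$ in $H^{210}\times H^{210}$. For $[k]\le M$ let $\omega_k^*(z_S)$ be the corresponding renormalized KdV frequency $\omega_n-(2\pi n)^3$, and for $[k]>M$ let $\omega^*_k:=0$. Define
\begin{equation}\label{N0}
\Omega_k(z_S):=-\lambda_k/\eta+\omega_k^*(z_S),\qquad \cN(z):=\big(\ii\Omega_k(z_S)z_k\big)_{k\in\cZ}.
\end{equation}
Consider the maps $({\cal S}z)_k=z_{-k}$ and $({\cal T}z)_k=e^{2\pi\ii k/N}z_k$. A holomorphic map is called {\em symmetric} if it preserves real points and commutes with ${\cal S}$ and ${\cal T}$. A holomorphic vector field is called {\em admissible} if it is real, commutes with ${\cal T}$, and anticommutes with ${\cal S}$. The fields $X$ and $\cN$ are admissible. On pairs, ${\cal S}$ is the reflection $\check q(x)=q(-x)$, and ${\cal T}$ translates $v^\pm$ by $\pm1/N$. Hence $\Psi$ is symmetric.

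We first remove the interaction of the two KdV components, as in \cite{SW}, \cite{BP}. Let
$$Q^\pm(v):=3\partial_x\big(v^\pm\partial_x^{-1}\check v^\mp\big)+\frac32\Big((\check v^\mp)^2-\int_0^1(v^\mp)^2dx\Big),\qquad \Gamma(v):=\iota\big(v+\eta Q(v)\big).$$
The map $\Gamma$ is symmetric. Set
$$q(z_S):=\Gamma\circ\Psi(z_S),\qquad W_k(z_S):=d(\Gamma\circ\Psi)(z_S)e_k,\quad [k]\le M .$$
For a vector $W_k(z_S)$ with $k\in S^\bot$, the defect in the linearized equation is
$${\cal R}_k:=dX(q)W_k-dW_k[\cN(z_S,0)]-\ii\Omega_kW_k .$$

\begin{lemma}\label{low}
One has $\|X(q)-dq[\cN(z_S,0)]\|\le C\eta$, and $\|{\cal R}_k\|\le C/N$ for $k\in S^\bot$ with $[k]\le M$.
\end{lemma}
\begin{proof}
We have $\lambda_n=\lambda_{N-n}=2\pi n-\eta(2\pi n)^3+O(\eta^2|n|^5)$. Hence for $v$ in a bounded subset of complex $H^6$,
$$X(\iota v)=\iota\Big(-\eta^{-1}\partial_xv^\pm-\partial_x^3v^\pm+3\partial_x(v^\pm+\check v^\mp)^2\Big)+O(\eta)\quad\text{in }\ell^1 .$$
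Indeed, the terms of \eqref{X} with $n\ge3$ are $O(\eta)$ because $[\,\cdot\,]$ is subadditive. In the quadratic term, truncation and aliasing involve a mode $|n|\ge N/4$ of $v$, and contribute $O(N^{-4})$.

Let $X^0$ be the KdV vector field on pairs minus $\eta^{-1}\partial_x$. Direct differentiation gives
$$\partial_xQ^\pm(v)-dQ^\pm(v)[\partial_xv]=3\partial_x\big(2v^\pm\check v^\mp+(\check v^\mp)^2\big).$$
Therefore $X\circ\Gamma-d\Gamma[X^0]=O(\eta)$ on bounded subsets of complex $H^7$. In Birkhoff coordinates, $X^0$ is the rotation field with frequencies $-2\pi n/\eta+\omega_n$. For $|n|\le M$ replace these by $-\lambda_n/\eta+\omega_n^*$, and call the resulting field $\widetilde\cN$. On bounded subsets of $H^7$ the change is $O(\eta)$ in $H^2$. Hence
$$X\circ\Gamma\circ\Psi-d(\Gamma\circ\Psi)[\widetilde\cN]=O(\eta)$$
on a fixed complex $H^7$-neighbourhood of $\cK$. Evaluation at $z_S$ gives the first claim. For $k\in S^\bot$, the derivatives of all actions at $z_S$ in the direction $e_k$ vanish. So the derivative of the left hand side in this direction is ${\cal R}_k$, and Cauchy's estimate bounds it by $C\eta M^7$.
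\end{proof}

The next lemma is the lattice counterpart of the expansion of $W_n$ in \cite[Theorem 2.1]{KM}.

\begin{lemma}\label{high}
For $[k]>M$ there are holomorphic vectors $W_k(z_S)$ with
$$\|W_k-e_k\|\le C/M,\qquad \|{\cal R}_k\|\le CB/M,$$
such that $z\mapsto\sum_{[k]>M}z_kW_k(z_S)$ is symmetric.
\end{lemma}
\begin{proof}
Let $b:=\Pi_Bq$ and ${\sf L}:={\rm diag}(-\ii\lambda_k/\eta)$. Then $\|b\|\le C$ and $\|q-b\|\le CB^{-208}\le N^{-2}$. By Lemma \ref{low} and \eqref{X},
$$db[\cN]={\sf L}b+O(1),\qquad dX(q)e_k={\sf L}e_k+\sC e_k+O(1/N),\qquad \sC e_k:=\sum_{j,m}6\ii\lambda_{k+m}b_j\,e_{k+m}.$$
The sum runs over $j\in\cZ$ with $[j]\le B$ and over $m\in\{j,j+N\}$. All operators below are applied only to vectors $e_k$ with $[k]\ge M/2$. On operator valued polynomials in $b$, consider the derivation
$${\cal D}{\sf U}:=d{\sf U}(b)[{\sf L}b]+{\sf UL}-{\sf LU}.$$
The equation ${\cal D}\sG=\sC$ is solved by
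$$\sG e_k:=\sum_{j,m}{\sf g}_{jm}(k)\,b_j\,e_{k+m},\qquad {\sf g}_{jm}(k):=\frac{6\eta\lambda_{k+m}}{\lambda_{k+m}-\lambda_k-\lambda_j}.$$
Split $\sC=\sC^0+\sC^1$ and $\sG=\sG^0+\sG^1$ according as $m$ is within distance $B$ of $0$ or of $N$ modulo $2N$.

In the second case $\lambda_{k+m}=-\lambda_k+O(B)$, so that $\sG^1e_k=O(\eta)$. In the first case, if $j=m$, the denominator equals
$$-8N\sin\frac{\pi m}{2N}\,\sin\frac{\pi k}{2N}\,\sin\frac{\pi(k+m)}{2N}.$$
If $j=m+N$, it equals minus this expression with $k$ replaced by $k+N$. Regarding $k$ as a real variable, we obtain $|{\sf g}_{jm}|\le C[k]^{-1}$ and $|\partial_k{\sf g}_{jm}|\le C[k]^{-2}$ in the first case. The vector $[\sG^0,\sC^0]e_k$ is the sum of the terms $b_jb_{j'}e_{k+m+m'}$ with coefficients
$$6\ii\big({\sf g}_{jm}(k+m')\lambda_{k+m'}-\lambda_{k+m+m'}{\sf g}_{jm}(k)\big)=O(B/[k]).$$
Since $\|\sC e_k\|\le C[k]$, it follows that
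$$[\sG^0,\sC^0]e_k=O(B/[k]),\qquad [\sG^1,\sC]e_k=O(1/N),\qquad [\sG^0,\sC^1]e_k=O(1).$$
In the monomials of the last commutator, $m+m'$ is close to $N$. The derivation ${\cal D}$ multiplies them by $\ii\eta^{-1}(\lambda_{k+m+m'}-\lambda_k-\lambda_j-\lambda_{j'})$, which has modulus at least $\eta^{-1}$. Division by these numbers yields ${\sf H}$, quadratic in $b$, with ${\cal D}{\sf H}=-\frac12[\sG^0,\sC^1]$ and ${\sf H}e_k=O(\eta)$.

Put ${\sf U}:=\Id+\sG+\frac12\sG^2+{\sf H}$ and $W_k:={\sf U}e_k$. Then
$$({\cal D}{\sf U}-\sC{\sf U})e_k=\big(\tfrac12[\sG,\sC]+{\cal D}{\sf H}-\tfrac12\sC\sG^2-\sC{\sf H}\big)e_k=O(B/[k]).$$
Moreover $W_k-e_k$ and its derivative with respect to $b$ are $O(1/[k])$. This proves both estimates. The coefficients of ${\sf U}$ are real and do not change when all indices change sign, and the indices are conserved modulo $N$. This gives the symmetry.
\end{proof}

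We can now define the coordinates:
$$\Psi_N(z):=q(z_S)+\sum_{k\in S^\bot}z_kW_k(z_S).$$

\begin{theorem}\label{coord}
The map $\Psi_N$ is symmetric. For $\|z_\bot\|\le1/N$, the operator $d\Psi_N(z)$ and its inverse are bounded on $\ell^1$ by a constant. The pullback $X_0:=(d\Psi_N)^{-1}X\circ\Psi_N$ is admissible, and $X_0=\cN+Y_0$ with
\begin{equation}\label{Y0}
\|Y_0(z)\|\le C\big(N^{-2}+N^{-9/100}\|z_\bot\|+N\|z_\bot\|^2\big).
\end{equation}
\end{theorem}
\begin{proof}
The norm of an operator on $\ell^1$ is the supremum of the norms of its columns. By (B2), $d\Psi(z_S)=\Id+{\sf K}$, where ${\sf K}$ is bounded from $L^2$ to $H^1$ and hence compact from $\ell^2$ to $\ell^1$. The inverse has the same form. So $\Id+{\sf K}$ is invertible on $\ell^1$, and ${\sf K}-\Pi_M{\sf K}\Pi_M\to0$ on $\ell^1$. Both statements are uniform, as $z_S$ ranges over a relatively compact subset of $L^2$.

For $[k]\le M$ we have $W_k=\iota(e_k+{\sf K}e_k)+O(\eta M^2)$. Together with Lemma \ref{high}, this shows $\|W_k\|\le C$ for all $k$. After shrinking the neighbourhood of $\cK$, Cauchy's estimate bounds the $z_S$-derivative of $\sum_{S^\bot}z_kW_k$ by $Cd^{210}/N=o(1)$. Thus $d\Psi_N=\Id+\Pi_M{\sf K}\Pi_M+o(1)$, which gives the bounds for $d\Psi_N$ and its inverse. Finally $\|d^2X\|\le CN$ on bounded sets, so
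$$X(\Psi_N)-d\Psi_N[\cN]=X(q)-dq[\cN]+\sum_{k\in S^\bot}z_k{\cal R}_k+O(N\|z_\bot\|^2).$$
Now \eqref{Y0} follows from Lemmas \ref{low} and \ref{high}.
\end{proof}

\section{The KAM iteration}\label{sec3}
Fix $\beta\in(\theta,1)$ with $\beta/(1+\beta)<\theta$. For a small $\kappa\in(0,1/4]$ and $j\ge0$ define
$$\e_0:=N^{-1/20},\quad \e_{j+1}:=\e_j^{5/4},\quad \gamma_j:=\e_j^{1/200},\quad r_j:=\gamma_j^2,\quad P_j:=\gamma_j^{-\kappa/1000},$$
$$\rho_0:=N^{-3/2},\qquad \rho_{j+1}:=\e_j^{1/2}\rho_j,\qquad |z|_j:=\|z_S\|+\rho_j^{-1}\|z_\bot\| .$$
Define $m_j$ by $e^{w(m_j)}=P_j$. The widths of analyticity in the angles will be given by
$$s_j:=\sum_{i\ge j}\delta_i,\qquad \delta_i(t):=2\kappa w(m_i)\min(1,t/m_i)^\beta .$$
The function $s_j$ is increasing and concave, hence subadditive. Since $w(m_{i+1})=\frac54w(m_i)$, summation of two geometric series gives $s_0\le C_\theta\kappa w$. We fix $\kappa=\kappa(\theta)$ with $C_\theta\kappa\le\frac12$. Then
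\begin{equation}\label{sj}
s_0(t)\le\min\big(\tfrac12w(t),\,Cm_0^{\theta-\beta}t^\beta\big),\qquad s_j(t)\ge\kappa w(t)\quad\text{for }t\ge m_j .
\end{equation}
For $\ell\in\Z^{S_+}$ let $|\ell|$ be its $\ell^1$-norm and $\delta_j(\ell):=\sum|\ell_k|\delta_j([k])$. With $K:=2\cdot10^5\kappa^{-2}$, put
$$\Lambda_j:=\big\{\ell:\ \delta_j(\ell)\le2\log(1/\e_j)\big\}=\Big\{\ell:\ \sum|\ell_k|\min(1,[k]/m_j)^\beta\le K\Big\}.$$
From now on $d\le N^a$, where $a=a(\theta)$ is so small that $d^{K+300}\le P_0^{\kappa/2}$.

\begin{lemma}\label{entropy}
The numbers $\#\Lambda_j$, $\max_{\Lambda_j}|\ell|$, and $\sum_{\ell\in\Z^{S_+}}e^{-\delta_j(\ell)/2}$ are at most $P_j$.
\end{lemma}
\begin{proof}
Write $m=m_j$. Clearly $|\ell|\le Km^\beta$ on $\Lambda_j$. For $x>0$ one has $\prod_{n\ge1}\coth(xn^\beta/2)\le\exp(Cx^{-1/\beta})$. So the number of choices for the components of $\ell\in\Lambda_j$ with $[k]\le m$ is at most $\exp(xKm^\beta+Cx^{-1/\beta})$. After optimizing in $x$, this is $\exp(Cm^{\beta/(1+\beta)})=P_j^{o(1)}$. For the other components there are at most $(4d+1)^K$ choices. The sum factorizes over the modes. The modes $[k]\le m$ contribute at most $\exp(Cm^{(\beta-\theta)/\beta})=P_j^{o(1)}$, and the others at most $(1+4P_j^{-\kappa})^{2d}\le2$.
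\end{proof}

For $\varphi\in\C^{S_+}$, let $R_\varphi$ multiply $z_{\pm k}$, $k\in S_+$, by $e^{\pm\ii\varphi_k}$ and leave $z_\bot$ fixed. Let $\T(s)$ be the strip $|{\rm Im}\,\varphi_k|\le s([k])$. The $j$th step takes place near the complexified orbit of a real {\em base point} $z^{(j)}\in\C^S$:
$$\cV_j(s,r):=\big\{z:\ |z-(R_\varphi z^{(j)},0)|_j<r\ \text{ for some }\varphi\in\T(s)\big\},\qquad \cV_j:=\cV_j(s_j,r_j).$$
We start from a point $z^{(0)}=\xi$ of $\cK_S$, the set of elements of $\cK$ supported in $S$. By \eqref{sj} and since $d^{210}r_0\to0$, the components $z_S$ of points in $\cV_0$ are at distance $o(1)$ from $\cK$ in $H^{210}$. So Theorem \ref{coord} applies, and \eqref{Y0} gives $|Y_0|_0\le\e_0$ on $\cV_0$.

A function of $z_S$ is called {\em invariant} if it is constant on the orbits of $R_\varphi$. For such a function and $k\in S_+$ we write $\partial_{I_k}f:=2\pi[k]z_k^{-1}\partial_{z_{-k}}f$. For functions of the actions $I_k=z_kz_{-k}/(2\pi[k])$ this is the usual derivative. It is holomorphic by part (ii) of the next lemma.

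\begin{lemma}\label{two}
(i) Let $G:\T(s_j)\to\C^\cZ$ be periodic and holomorphic, with $\|G\|\le1$ and $G(\varphi+\varphi^*)={\cal T}G(\varphi)$, where $\varphi^*_k=2\pi k/N$. Then $|G_k(\varphi)|\le P_je^{-s_{j+1}([k])}$ for real $\varphi$.

\noindent
(ii) Let $f(z_S)$ be holomorphic on $\cV_j(s,r)$, with $|f|\le1$, and suppose that $f$ transforms under $R_\varphi$ like the coordinate $z_k$, $k\in S$. Then $f/z_k$ is holomorphic and invariant, and is bounded by $8/r$ on $\cV_j(s,r/2)$.
\end{lemma}
\begin{proof}
(i) The $\ell$th Fourier coefficient of $G_k$ vanishes unless $\sum n\ell_n\equiv k$. In that case $[k]\le\sum|\ell_n|[n]$. By subadditivity of $s_{j+1}$, the coefficient is then at most $e^{-\delta_j(\ell)}e^{-s_{j+1}([k])}$. Now apply Lemma \ref{entropy}.

(ii) The function $z_{-k}f$ is invariant. It is therefore unchanged when $z_k$ and $z_{-k}$ are exchanged, first at real points and then on the whole connected domain. Hence $f$ vanishes on $\{z_k=0\}$. The bound is clear if $|z_k|\ge r/8$. Otherwise it follows from the maximum principle in the variable $z_k$.
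\end{proof}

A {\em normal form} is a vector field $\cN_j=(\ii\Omega^{(j)}_k(z_S)z_k)_k$, where the $\Omega^{(j)}_k=-\Omega^{(j)}_{-k}$ are invariant and real at real points. The inductive hypothesis is the following.
\begin{description}
\item[$({\bf H}_j)$] The field $X_j=\cN_j+Y_j$ is admissible on $\cV_j\subset\cV_0$, $\cN_j$ is a normal form, and $|Y_j|_j\le\e_j$. The functions $\Omega_k^{(j)}-\Omega_k$, their first two differentials, and their derivatives $\partial_{I_n}$ are bounded by $\sum_{i<j}\e_i^{3/4}$.
\end{description}
We have just checked $({\rm H}_0)$. Let ${\cal M}_j$ be the set of $\n=(n_1,\dots,n_{N-1})\in\Z^{N-1}$ with
$$\ell:=\n|_{S_+}\in\Lambda_j\setminus\{0\},\qquad \sum_{k\notin S_+}|n_k|\le2,\qquad \sum_kkn_k\equiv0 .$$
The nonresonance condition at step $j$ reads
\begin{equation}\label{NR}
|\n\cdot\Omega^{(j)}(z^{(j)})|\ge\gamma_j\qquad\text{for all }\n\in{\cal M}_j .
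\end{equation}

\begin{lemma}\label{step}
Assume $({\rm H}_j)$ and \eqref{NR}. There are a base point $z^{(j+1)}$ and a symmetric map $\phi_j=\Id+F:\cV_{j+1}\to\cV_j$ such that $X_{j+1}:=\phi_j^*X_j$ satisfies $({\rm H}_{j+1})$. The $S$-component $\psi_j$ of $\phi_j$ depends only on $z_S$, and $\psi_j(z^{(j+1)})=z^{(j)}$. Moreover,
\begin{align}
|F|_j,\ |dF|_j,\ |\Omega_k^{(j+1)}-\Omega_k^{(j)}|&\le\e_j^{3/4}\quad\text{on }\cV_j(s_j,r_j/8),\label{Fest}\\
\|R_\varphi(z^{(j+1)}-z^{(j)})\|&\le\e_j^{3/4}\quad\text{on }\T(s_{j+1}).\label{shift}
\end{align}
\end{lemma}
\begin{proof}
We drop the index $j$ where no confusion can arise.

{\em Truncation.} Let $Y'(z):=\big(Y_S(z_S,0),\,Y_\bot(z_S,0)+\partial_{z_\bot}Y_\bot(z_S,0)z_\bot\big)$ and expand
$$R_{-\varphi}Y'(R_\varphi z)=\sum_\ell e^{\ii\ell\cdot\varphi}Y'_\ell(z).$$
On $\cV_j(s_j,r/2)$, the part of $Y'_\ell$ independent of $z_\bot$ is bounded by $\e$, and its matrix part by $2\e/r$. Let $Z$ consist of the $S$-component of $Y'_0$ and the diagonal of its matrix part. By Lemma \ref{two}(ii), $Z_k=z_kf_k(z_S)$, where $f_k$ is invariant and $|f_k|\le C\e/r$ on $\cV_j(s_j,r/4)$. Reversibility gives $f_{-k}=-f_k$, and reality gives $f_{-k}=\overline{f_k}$ at real points. So $\cN_{j+1}:=\cN_j+Z$ is a normal form. By Cauchy's estimate and Lemma \ref{two}(ii), the derivatives of $f_k$ which occur in $({\rm H}_{j+1})$ are at most $Cd\e r^{-3}\le\e^{3/4}$ on $\cV_j(s_j,r/8)$.

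{\em The homological equation.} We solve
$$dF[\cN_j]-d\cN_j[F]=Y'':=\sum_{\ell\in\Lambda_j}Y'_\ell-Z .$$
The left hand side is $\cL_0F-\cL_1F$, where
$$(\cL_0F)_k=dF_k[\cN_j]-\ii\Omega^{(j)}_kF_k,\qquad (\cL_1F)_k=\ii z_k\,d\Omega^{(j)}_k[F_S].$$
The operator $\cL_0$ multiplies the $S$-components, the $k$th normal component, and the $(k,l)$ matrix entry of $Y'_\ell$ by $\ii$ times
$$\ell\cdot\Omega^{(j)},\qquad \ell\cdot\Omega^{(j)}-\Omega^{(j)}_k,\qquad \ell\cdot\Omega^{(j)}+\Omega^{(j)}_l-\Omega^{(j)}_k,$$
respectively. Since $Y$ commutes with ${\cal T}$, the divisors which occur for $\ell\ne0$ are of the form $\n\cdot\Omega^{(j)}$ with $\n\in{\cal M}_j$. They are invariant and have Lipschitz constant at most $CP$. By \eqref{NR} their modulus is at least $\gamma/2$ on $\cV_j$. For $\ell=0$, only the entries with $l=k+N$ occur, and their divisor is $2\lambda_k/\eta+O(1)$. So $\cL_0^{-1}Y''$ is defined by division.

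The image of $\cL_1$ consists of fields $(z_kg_k(z_S))_k$ with $g_{-k}=-g_k$. Division by $\ii\ell\cdot\Omega^{(j)}$ preserves this form, and $\cL_1$ annihilates such fields by invariance of the frequencies. Hence
$$F:=\cL_0^{-1}Y''+\cL_0^{-1}\cL_1\cL_0^{-1}Y''$$
is a solution. It is symmetric, and $F_S$ depends only on $z_S$. As the norms are of $\ell^1$ type, entrywise division costs at most a factor $2/\gamma$. Therefore $|F|_j\le CP\e\gamma^{-2}\le\e\gamma^{-3}$ on $\cV_j(s_j,r/2)$, and $|dF|_j\le4\e\gamma^{-5}$ on $\cV_j(s_j,r/4)$. This proves \eqref{Fest}.

{\em The new base point.} By the contraction principle, $\psi_j$ has a unique local inverse near each point $R_\varphi z^{(j)}$, $\varphi\in\T(s_j)$. Put $z^{(j+1)}:=\psi_j^{-1}(z^{(j)})$. Lemma \ref{two}(i), applied to $\psi_j^{-1}(R_\varphi z^{(j)})-R_\varphi z^{(j)}$, gives
$$|z_k^{(j+1)}-z_k^{(j)}|\le P\e\gamma^{-3}e^{-s_{j+1}([k])}.$$
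This implies \eqref{shift} and $\cV_{j+1}\subset\cV_j(s_{j+1},2r_{j+1})$.

{\em The new error.} One has
$$(\Id+dF)Y_{j+1}=\big(\cN_j\circ\phi_j-\cN_j-d\cN_j[F]\big)+(Y\circ\phi_j-Y)-dF[Z]+\sum_{\ell\notin\Lambda_j}Y'_\ell+(Y-Y').$$
The constants $\lambda_k/\eta$ do not contribute to $d^2\cN_j$. So the first three terms are $O(\e^2\gamma^{-6})$ in $|\cdot|_j$. For $\varphi\in\T(\delta_j)$, the operators $R_{\pm\varphi}$ have norm at most $P$ and map $\cV_{j+1}$ into $\cV_j(s_j,r/2)$. Hence $|Y'_\ell|_j\le2\e Pe^{-\delta_j(\ell)}$ on $\cV_{j+1}$, and by Lemma \ref{entropy} the fourth term is at most $2\e^2P^2$. On $\cV_{j+1}$ we have $\|z_\bot\|/\rho_j\le\e^{1/2}r/4$. Thus $Y-Y'$ has $S$-component $O(\e^{3/2})$ and normal component $O(\e^2)$ in $|\cdot|_j$. Passing to $|\cdot|_{j+1}$ multiplies the normal components by $\e^{-1/2}$. Altogether $|Y_{j+1}|_{j+1}\le C\e^{3/2}\gamma^{-6}\le\e_{j+1}$.
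\end{proof}

\begin{theorem}\label{kam}
Let $\xi\in\cK_S$ be such that \eqref{NR} holds at every step and no component of $\lim z^{(j)}$ vanishes. Then \eqref{X} has a KAM torus $\mathfrak T=U(\T^{S_+})$, with frequencies $\varpi$, such that:
\begin{description}
\item[(i)] $\|U(\varphi)-q(R_\varphi\xi)\|\le C\e_0^{3/4}$ and $|\varpi_k-\Omega_k(\xi)|\le C\e_0^{3/4}$.
\item[(ii)] $|U_k(\varphi)|\le Ce^{-\kappa w([k])}$ for all $k$, and $\|U(0)-q(\xi)\|\le C\sum_{k\in S^\bot}e^{-\kappa w([k])}$.
\item[(iii)] All Lyapunov exponents on $\mathfrak T$ vanish.
\item[(iv)] If $0<\zeta\le N^{-40}$, a solution which starts within distance $\zeta$ of $\mathfrak T$ stays within distance $\zeta^{1/20}$ of $\mathfrak T$ for $|\tau|\le\zeta^{-1/50}$.
\end{description}
\end{theorem}
\begin{proof}
Let $\widetilde U_j(\varphi):=\phi_0\circ\dots\circ\phi_{j-1}(R_\varphi z^{(j)},0)$, $U_j:=\Psi_N\circ\widetilde U_j$, and $\Theta_j:=\Psi_N\circ\phi_0\circ\dots\circ\phi_{j-1}$. The norms $|\cdot|_j$ increase with $j$. By \eqref{Fest}, $d\Theta_j$ is therefore bounded by $C$ from $|\cdot|_j$ to $\|\cdot\|$, and its inverse is bounded by $C/\rho_j$. From \eqref{Fest} and \eqref{shift},
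\begin{equation}\label{tel}
\|\widetilde U_{j+1}-\widetilde U_j\|+\|U_{j+1}-U_j\|\le C\e_j^{3/4}\qquad\text{on }\T(s_{j+1}).
\end{equation}
The width of this strip is at least a constant times a negative power of $\log(1/\e_j)$. So $U_j$ converges in $C^\infty$ to a map $U$. The vectors $\varpi_j:=(\Omega_k^{(j)}(z^{(j)}))_{k\in S_+}$ converge to some $\varpi$, with an error $O(\e_j^{3/4})$ in each component. Since $X(U_j)-\varpi_j\cdot\partial_\varphi U_j=O(\e_j)$, the limit solves the invariance equation, and (i) holds.

If $\ell\ne0$, then $N\ell\in{\cal M}_j$ for large $j$, so $\ell\cdot\varpi\ne0$ by \eqref{NR}. The $S$-component of $\widetilde U_j$ is $\psi_0\circ\dots\circ\psi_{j-1}(R_\varphi z^{(j)})$, and the differential of $\psi_0\circ\dots\circ\psi_{j-1}$ is within $\frac12$ of the identity. As no component of $\lim z^{(j)}$ vanishes, $U$ is an immersion.

(ii) By \eqref{tel}, Lemma \ref{two}(i) and \eqref{sj}, the $k$th components of both differences in \eqref{tel} are bounded, for real $\varphi$, by
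$$C\e_j^{3/4}P_{j+1}e^{-s_{j+2}([k])}\le\e_j^{1/2}e^{-\kappa w([k])}.$$
For $[k]\le m_{j+2}$ we used that $e^{\kappa w([k])}\le P_{j+2}$. By the Gevrey statement in (B1), the $k$th component of $U_0$ is $O(e^{-w([k])/4})$. This gives the first bound. The second follows because $\widetilde U_j(0)$ has $S$-component $\xi$ for all $j$, and $\widetilde U_0$ has no normal component.

(iii) Under $\Theta_j$, the torus is the image of an invariant torus of $X_j$ which lies within distance $C\e_j^{3/4}$ of the real orbit of $z^{(j)}$. Let $\widehat z$ solve the linearized equation along it, and put $p:=\max_k|d\Omega_k^{(j)}[\widehat z]|$. Then $|\partial_\tau|\widehat z|_j|\le Cp+\e_j^{3/4}|\widehat z|_j$. Since $d\Omega_k^{(j)}[X_j]=d\Omega_k^{(j)}[Y_j]$, also $|\partial_\tau p|\le\e_j^{3/4}|\widehat z|_j$. So the exponents are $O(\e_j^{3/8})$ for every $j$.

(iv) Choose $j$ with $\zeta^{1/10}\le\e_j<\zeta^{2/25}$. Then $\rho_j\ge N^{-3/2}\e_j^2$, whence $C\zeta/\rho_j\le\e_j$. Lift through $\Theta_j$ the segment from the nearest point of $\mathfrak T$ to the initial datum. This gives a real preimage of the datum at $|\cdot|_j$-distance $O(\e_j^{3/4})$ from the real orbit of $z^{(j)}$. The flow of $\cN_j$ preserves all $|z_k|$. So along the flow of $X_j$ this distance changes at a rate of at most $\e_j$, and it remains $O(\e_j^{3/4})$ for $|\tau|\le\e_j^{-1/4}$. Now apply $\Theta_j$ and \eqref{tel}.
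\end{proof}

\section{The nonresonance conditions}\label{sec4}
Let $\cG_j$ be the set of $\xi\in\cK_S$ for which \eqref{NR} holds at all steps before the $j$th. On $\cG_j$ we regard $z^{(j)}$ and $\Omega^{(j)}(z^{(j)})$ as functions of $\xi$. We first show that only few conditions can fail.

\begin{lemma}\label{count}
For each $\ell\ne0$ there is a set of at most $C|\ell|$ vectors $\n$ with $\n|_{S_+}=\ell$, independent of $j$ and $\xi$, outside of which the inequality in \eqref{NR} holds. We call these vectors critical.
\end{lemma}
\begin{proof}
Since $\Omega_k^{(j)}=-\lambda_k/\eta+O(1)$, the inequality can fail only if $|\n\cdot\lambda|\le C\eta|\ell|$. If $\n$ has a single normal index, it is determined modulo $N$ by $\ell$. If there are two, they contribute
$$\lambda_{l+m}-\lambda_l=4N\sin\frac{\pi m}{2N}\,\cos\frac{\pi(2l+m)}{2N},$$
where $m$ is determined modulo $N$ by $\ell$ and is not a multiple of $2N$. The factor in front of the cosine has modulus at least $4$. So the cosine lies in an interval of length $C|\ell|N^{-2}$, which leaves at most $C|\ell|^{1/2}$ values of $l$.
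\end{proof}

\begin{lemma}\label{whit}
(i) The functions $z^{(j)}$ and $\Omega_k^{(j)}(z^{(j)})$ extend holomorphically to a neighbourhood of each point of $\cG_j$. On $\cG_j$, they and their differentials differ from those for $j=0$ by at most $\e_0^{1/2}$.

\noindent
(ii) Let $\xi(t)\in\cK_S$ be a curve on an interval of length at most $C$, with $\|\xi'\|^2+\|\xi''\|\le Cd$. Let $f$ be ${\rm Re}\,z_k^{(j)}$ or $\n\cdot\Omega^{(j)}(z^{(j)})$ with $\n\in{\cal M}_j$. Then for $\gamma>0$ and $0<h\le1$,
$${\rm meas}\big\{t:\ \xi(t)\in\cG_j,\ |f|\le\gamma,\ |\partial_tf|\ge h\big\}\le P_j^3\gamma h^{-2}.$$
\end{lemma}
\begin{proof}
In Lemma \ref{step}, the base point enters the definitions of $F$, $\cN_{j+1}$ and $X_{j+1}$ only through their domains. So the constructions for different $\xi$ agree wherever both are defined. For $i<j$, the formula $z^{(i+1)}=\psi_i^{-1}\circ\dots\circ\psi_0^{-1}(\xi)$ makes sense on the complex ball of radius $r_{i+1}/4$ around any point of $\cG_j$. By \eqref{Fest}, the increments from step $i$ to step $i+1$ of the functions in (i) are $O(\e_i^{3/4})$ on this ball. Cauchy's estimate gives (i).

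For $\xi,\xi'\in\cG_j$, the first order Taylor remainder of such an increment is at most $C\e_i^{3/4}r_{i+1}^{-2}\|\xi-\xi'\|^2$. For $\|\xi-\xi'\|\le r_{i+1}/8$ this is Cauchy's estimate. Otherwise it follows from the bounds for the increment and its differential. Summing over $i$, we get
$$|f(t')-f(t)-\partial_tf(t)(t'-t)|\le P_j^2|t'-t|^2\qquad\text{if }\xi(t),\xi(t')\in\cG_j .$$
So two points of the set in (ii) at distance at most $h/(2P_j^2)$ are at distance at most $4\gamma/h$. Subdividing the interval proves (ii).
\end{proof}

Let $A:=\partial_I\omega^*$ be the twist operator of (B3). For pairs it is block diagonal. In the two propositions below, $S_+:=J^+\cup(N-J^-)$.

\begin{proposition}\label{meas1}
In the setting of Theorem \ref{thm1}, let $\xi_{\pm k}(I):=\sqrt{2\pi[k]I_k}$, $k\in S_+$. The measure of the set of $I\in\Xi$ for which $\xi(I)$ violates the hypotheses of Theorem \ref{kam} tends to zero.
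\end{proposition}
\begin{proof}
Consider the integer vectors $\n$, indexed by all KdV modes of a pair, with $\ell=\n|_{S_+}\ne0$ and $|\n|\le|\ell|+2$. The gradient $\nabla_I(\n\cdot\omega^*)=(A\n)|_{S_+}$ is analytic in $I$ and equals $-6\ell$ at $I=0$. So for almost every $I$, none of these gradients vanishes and the $S_+\times S_+$ block of $A$ is invertible. The normal columns of $A$, restricted to $S_+$, tend to zero. Hence the normal contributions to $(A\n)|_{S_+}$ form a compact set. It follows that $|\nabla_I(\n\cdot\omega^*)|\ge c|\n|$ for all these $\n$, first at such a point $I$ and then on a ball around it.

Finitely many such balls cover $\Xi$ up to a set of arbitrarily small measure. On each of them, Lemma \ref{whit}(i) shows that at every point some partial derivative of $\n\cdot\Omega^{(j)}(z^{(j)})$ has modulus at least $c$. By Lemmas \ref{entropy}, \ref{count} and \ref{whit}(ii), the measure excluded is at most $C\sum_jP_j^5\gamma_j\to0$. The components of $\lim z^{(j)}$ do not vanish by \eqref{shift}.
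\end{proof}

We turn to the setting of Theorem \ref{thm2}, where $d=\lfloor N^a\rfloor$ and $S=\{[k]\le d\}$. Let ${\cal B}$ be the set of real pairs with $|v_n^\pm|\le R_0e^{-4w(|n|)}$. By \eqref{gauss} and Lemma \ref{inv}, for large $R_0$ there is a compact set ${\cal C}\subset{\cal B}$ with $\PP({\cal C})>1-\varepsilon/2$ on which $A$ is invertible.

For $v\in{\cal B}$ solve $\tilde v+\eta\Pi_dQ(\tilde v)=\Pi_dv$ by the contraction principle in the algebra with norm $\sum e^{3w(|n|)}|v_n|$. Then $\tilde v-\Pi_dv=O(\eta d)$ in this norm. Set $\xi(v):=\Pi_d\Phi(\tilde v)$. By (B1) we can choose $R$ such that $\Phi(\tilde v)\in\cK$. The tails beyond $d$ of $v$, $Q(\tilde v)$ and $\Phi(\tilde v)$ are then $O(e^{-w(d)/2})$ in $H^2$. Hence
\begin{equation}\label{data}
\|q(\xi(v))-\iota v\|\le Ce^{-w(d)/2},\qquad \|\xi(v)-\Phi(v)\|_{H^1}\le N^{-1}.
\end{equation}
Along the coordinate lines in ${\cal B}$, the map $\xi$ satisfies the assumptions of Lemma \ref{whit}(ii).

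Let $L$ be the number which Proposition \ref{nondeg} associates with $K+2$. We decrease $a=a(\theta)$ so that $d^{K+1}\gamma_0^{1/L}\to0$.

\begin{proposition}\label{meas2}
The probability that $v\in{\cal C}$ and that $\xi(v)$ violates the hypotheses of Theorem \ref{kam} tends to zero.
\end{proposition}
\begin{proof}
All terms $o(1)$ below are uniform in $j$ and in $v\in{\cal C}$ with $\xi(v)\in\cG_j$. Note that $m_0\to\infty$. Put $h_j:=\gamma_j^{\kappa/40}=P_j^{-25}$.

{\em A sublevel estimate.} Let $G(z_S)$ be ${\rm Re}\,z_k$ or $\n\cdot\Omega^{(j)}(z_S)$, and let $\mu\ge m_0$ and $0<h\le1$. We claim that the event that, at the point $z^{(j)}$,
$$|G|\le\gamma,\qquad \|\nabla G\|_2\ge h,\qquad \|(\Id-\Pi_\mu)\nabla G\|_2\le P_j^{-1}\|\nabla G\|_2$$
has probability at most
\begin{equation}\label{sub}
P_j^6\,e^{5w(\mu)}\gamma h^{-2}.
\end{equation}
We may assume $\mu\le d$. By Lemma \ref{whit}(i), the differential of $v\mapsto z^{(j)}$ is $\Pi_d\,d\Phi(v)\Pi_d+o(1)$ on $\ell^2$. By (B2), $d\Phi(v)$ is an invertible, compact perturbation of the identity. Hence
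$$\|\Pi_\mu d\Phi(v)^t\nabla G\|_2\ge\|d\Phi(v)^t\nabla G\|_2-o(1)\|\nabla G\|_2\ge c\|\nabla G\|_2 .$$
So the derivative of $G(z^{(j)})$ with respect to one of the at most $4d$ real coordinates of $\Pi_\mu v$ has modulus at least $h/P_j$. These coordinates are independent, with densities bounded by $Ce^{5w(\mu)}$. Lemma \ref{whit}(ii) and Fubini's theorem give \eqref{sub}.

{\em Lower bounds for the amplitudes.} Apply \eqref{sub} to $G={\rm Re}\,z_k$ with $\mu=m_j$, $\gamma=h_j$ and $h=\frac12$. Outside an event of probability $P_j^{12}h_j\le h_j^{1/2}$,
\begin{equation}\label{amp}
|z_k^{(j)}|\ge h_j\qquad\text{for all }k\in S\text{ with }[k]\le m_j .
\end{equation}
If \eqref{amp} holds for all $j$, then no component of $\lim z^{(j)}$ vanishes, by \eqref{shift}.

{\em Divisors containing a low mode.} Let $m:=\min(m_j,d)$, and let $\n\in{\cal M}_j$ satisfy $\n':=\Pi_m\n\ne0$. By the definition of $\Lambda_j$, $|\n-\n'|\le K+2$. As $A=A(v)$ is invertible and $A+6$ is compact,
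$$\|\Pi_mA\Pi_M\n\|_2\ge\|A\n'\|_2-\|(\Id-\Pi_m)(A+6)\|\,\|\n'\|_2-(K+2)\|(A+6)(\Id-\Pi_m)\|\ge c\|\n'\|_2,$$
with operator norms taken on $\ell^2$. Let $G=\n\cdot\Omega^{(j)}$. By $({\rm H}_j)$, \eqref{data} and the continuity of $A$,
$$\Pi_m\partial_IG(z^{(j)})=\Pi_mA\Pi_M\n+o(1)\|\n'\|_2 .$$
Since $\partial_{z_{\mp k}}G=z_{\pm k}\partial_{I_k}G/(2\pi[k])$, the bound \eqref{amp} gives $\|\nabla G\|_2\ge h_j/P_j$.

Define $\mu\ge m_j$ by $e^{-\kappa w(\mu)}=h_j^3$, so that $e^{5w(\mu)}=\gamma_j^{-3/8}$. As $\cV_j\subset\cV_0$ is bounded, $|z_k^{(j)}|\le Ce^{-s_j([k])}$. By \eqref{sj} this is at most $Ch_j^3$ for $[k]>\mu$. Hence $\|(\Id-\Pi_\mu)\nabla G\|_2\le CP_j^2h_j^3$, and \eqref{sub} applies with $h=h_j/P_j$. There are at most $P_j^3$ critical vectors in ${\cal M}_j$. So the probability excluded at step $j$ is at most $P_j^{11}h_j^{-2}\gamma_j^{5/8}\le\gamma_j^{1/2}$.

{\em Divisors containing only high modes.} If $\Pi_m\n=0$, then $|\n|\le K+2$, and all indices of $\n$ satisfy $[k]>m_0$. By Lemma \ref{count}, there are $O(d^K)$ such critical vectors for all steps together. If \eqref{NR} fails for one of them, then by Lemma \ref{whit}(i) and \eqref{data},
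$$\big|\Pi_M\n\cdot\omega^*(v)-\n\cdot\lambda/\eta\big|\le2\gamma_0 .$$
Since $\ell\ne0$, for one of the two signs the part of $\Pi_M\n$ belonging to $v^\pm$ is nonzero and has its least index in $(m_0,d]$. Condition on $v^\mp$ and apply Proposition \ref{nondeg}. By the choice of $a$ and dominated convergence, the probability of the union of these events tends to zero.

As $\sum_j(h_j^{1/2}+\gamma_j^{1/2})\to0$, the proof is complete.
\end{proof}

\section{Summary of the proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec5}
\noindent
{\em Proof of Theorem \ref{thm1}.} Take $\sigma=1$, and choose $R$ such that $\xi(I)\in\cK$ for $I$ in a neighbourhood of $\Xi$. For large $N$, let $\Xi_N$ be the set of $I\in\Xi$ for which Theorem \ref{kam} applies to $\xi(I)$. For the other $N$, let it be empty. The measure estimate is Proposition \ref{meas1}. Property (T1) follows from Theorem \ref{kam}(i), since $\e_0^{3/4}=N^{-3/80}$, $q=\iota\Psi+O(\eta)$, and
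$$-\lambda_n/\eta+\omega_n^*=-2\pi n/\eta+\omega_n+O(\eta d^5),\qquad 1\le n\le d.$$
Properties (T2) and (T3) follow from items (ii) and (iii) of that theorem. \hfill$\square$

\medskip\noindent
{\em Proof of Theorem \ref{thm2}.} By Proposition \ref{meas2}, for large $N$, Theorem \ref{kam} applies to $\xi(v)$ with probability at least $1-\varepsilon$. Properties (T1)--(T3) follow as above, using the second estimate in \eqref{data}. The first estimate in \eqref{data} and Theorem \ref{kam}(ii) give
$$\|\iota v-U(0)\|\le\zeta:=e^{-\kappa w(d)/3}.$$
For large $N$ we have $\zeta^{1/50}\le\exp(-N^b)$. As $|\tau|\le|t|$, (T4) follows from Theorem \ref{kam}(iv). \hfill$\square$

\appendix
\section{Birkhoff map}\label{appA}
Let $H^s_0$ be the Sobolev space of real functions on $\R/\Z$ with zero mean, and $L^2_0=H^0_0$. As before, functions are identified with sequences $(z_n)_{n\ne0}$. We use the following known results.

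\begin{theorem}
There is a map $\Phi:L_0^2\to L_0^2$, with inverse $\Psi$, which has these properties.
\begin{description}
\item[(B1)] For every integer $s\ge0$, $\Phi$ is a real analytic diffeomorphism of $H^s_0$. It is canonical for the Gardner bracket and preserves the $L^2$-norm, so it commutes with translations. It transforms \eqref{kdv} into $\partial_\tau z_n=\ii\omega_nz_n$, where $\omega_n=-\omega_{-n}$ depends only on the actions $I_k=z_kz_{-k}/(2\pi k)$, $k\ge1$ {\rm\cite{KP}}. It commutes with the reflection $q\mapsto\check q$ {\rm\cite[Proposition D.1]{KM}}. For $c>0$ and $0<\theta<1$, it is also a real analytic diffeomorphism of the $\ell^2$-space with weight $e^{c|n|^\theta}$ {\rm\cite{KP1}}.
\item[(B2)] The maps $\Phi-\Id$ and $\Psi-\Id$ are real analytic from $L^2_0$ to $H^1_0$ {\rm\cite{KST}, \cite[Section 2]{KMo}}.
\item[(B3)] Let $\omega_n^*:=\omega_n-(2\pi n)^3$. The map $I\mapsto(\omega_n^*)_{n\ge1}$ is real analytic from a complex neighbourhood of the positive cone of $\ell^2$ to $\ell^2$. Its differential $A(I)$ satisfies $A(0)=-6\,\Id$, and $A(I)+6\,\Id$ is compact {\rm\cite[Section 1]{KMo}}.
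\item[(B4)] Let $q$ range over a finite gap manifold on which the $n$th gap is closed. Then
$$d\Psi(\Phi(q))e_n=e^{h_n(q)}\partial_xf_n^2,$$
where $h_n$ is a continuous complex valued function of $q$. Here $f_n$ is the limit, at the $n$th double eigenvalue, of the Floquet solutions of $-\partial_x^2+q$ with $f(0)=1$ and ${\rm Im}\,f'(0)>0$ {\rm\cite[Proposition 2.2]{KM}}.
\end{description}
\end{theorem}

Let $\PP_1$ be the law of one component in \eqref{gauss}.

\begin{lemma}\label{inv}
The zero set of a nonzero real analytic function on a connected open subset of $H^s_0$ is $\PP_1$-null. The operator $A(I(q))$ is invertible for $\PP_1$-almost every $q$.
\end{lemma}
\begin{proof}
At each zero, some iterated partial derivative in the Fourier coordinates does not vanish. So the zero set is covered by countably many sets of the form $\{g=0,\ \partial_ig\ne0\}$. Each of them meets the lines in the $i$th direction in discrete sets, and is null by Fubini's theorem.

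By (B3), $A(I(q))$ is Fredholm of index zero. So the set where it is not invertible is locally the zero set of a real analytic function, namely the determinant of a Schur complement. The interior of this set is therefore open and closed. It does not contain $0$, hence it is empty. Now apply the first statement.
\end{proof}

\section{Asymptotic expansions of the KdV frequencies}\label{appB}
Let $q$ be a finite gap potential. Denote by $E_0$ the bottom of the spectrum of $-\partial_x^2+q$, by $[E_k^-,E_k^+]$ its open gaps, and by $\mu_k(x)\in[E_k^-,E_k^+]$ the Dirichlet eigenvalues of $q(x+\cdot)$. For $E$ above the last open gap, put
$${\sf p}(x,E):=\sqrt{E-E_0}\,\prod_k\frac{\sqrt{(E-E_k^-)(E-E_k^+)}}{E-\mu_k(x)},\qquad p(E):=\int_0^1{\sf p}(x,E)\,dx .$$
We recall some classical facts, see \cite[Chapter 1]{GH}. Along the KdV flow, the Baker--Akhiezer function $\psi$ satisfies
$$-\psi_{xx}+q\psi=E\psi,\qquad \psi_\tau=(4E+2q)\psi_x-q_x\psi,\qquad \psi_x/\psi=-{\sf p}_x/(2{\sf p})+\ii{\sf p},$$
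and $\partial_x\psi^2$ solves the linearized KdV equation. The discriminant is $2\cos p(E)$, and the $n$th double eigenvalue $E_n$ satisfies $p(E_n)=\pi n$. By the Riccati equation for $\psi_x/\psi$, the coefficients in ${\sf p}=\sqrt E\,(1+\sum_{j\ge1}{\sf p}_jE^{-j})$ are universal differential polynomials in $q$.

\begin{lemma}\label{expand}
There are functions $c_i$, $i\ge1$, each real analytic on some $H^s_0$, such that for every $L$
$$\omega_n^*(q)=\sum_{i=1}^Lc_i(q)n^{-i}+O(n^{-L-1}),$$
uniformly on bounded sets of real $C^\infty$ potentials with zero mean.
\end{lemma}
\begin{proof}
Let first $q$ be a finite gap potential, let $n$ exceed the indices of its open gaps, and take $E=E_n$. By (B1) and (B4), $e^{\ii\omega_n\tau+h_n}\partial_xf_n^2$ solves the linearized KdV equation. So does $\partial_x\psi^2=\psi(\tau,0)^2\partial_xf_n^2$. By uniqueness they are proportional. Hence $2\arg\psi(\tau,x)-\omega_n\tau$ is bounded for $0\le x\le1$. Since $\partial_\tau\arg\psi=(4E_n+2q){\sf p}$, we get
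\begin{equation}\label{omega}
\omega_n=8\pi nE_n+4\Big\langle\int_0^1q\,{\sf p}(x,E_n)\,dx\Big\rangle,
\end{equation}
where $\langle\cdot\rangle$ is the time average. By (B3), the frequencies of the open gaps are rationally independent on a dense subset of each finite gap manifold. By continuity, \eqref{omega} therefore also holds when $\langle\cdot\rangle$ is the average over the isospectral torus. By (B1), this average of the integral of a differential polynomial is a real analytic function on some $H^s_0$.

Now let $q$ range over a bounded subset of $C^\infty$, and let $q_n:=\Psi(\Pi_{n/2}\Phi(q))$. By (B1), $q_n-q=O(n^{-\infty})$ in every $H^s_0$, and the isospectral tori of the $q_n$ stay in a bounded subset of $C^\infty$. In particular their gap lengths decay faster than any power, uniformly \cite[Section 2]{KST}. On these tori,
$$\log\frac{{\sf p}}{\sqrt E}=\frac12\log\Big(1-\frac{E_0}E\Big)+\frac12\sum_{k\le n/2}\sum_\pm\int_{E_k^\pm}^{\mu_k(x)}\frac{dt}{E-t}.$$
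For $E=E_n$ and large $n$ we have $|t|\le E/2$ in all the integrals. Expanding $(E-t)^{-1}$ shows that the expansion of ${\sf p}$ holds at $E=E_n$ to every order, with uniform remainder.

Solve $p(E_n)=\pi n$ for $\sqrt{E_n}$ and insert the result in \eqref{omega}. This gives a uniform expansion of $\omega_n^*(q_n)$ in powers of $n$. Its coefficients are universal polynomials in torus averages of integrals of differential polynomials. Only negative powers occur, because $\omega_n^*\to0$ for each fixed finite gap potential. Finally, replacing $q_n$ by $q$ in $\omega^*_n$ and in the coefficients causes errors $O(n^{-\infty})$.
\end{proof}

\begin{lemma}\label{indep}
The set ${\cal I}$ of those $i$ for which $c_i$ is not identically zero is infinite. The functions $1$ and $c_i$, $i\in{\cal I}$, are linearly independent.
\end{lemma}
\begin{proof}
Let only the first gap of $q$ be open. Put ${\sf R}(E):=(E-E_0)(E-E_1^-)(E-E_1^+)$ and $\Sigma:=E_0+E_1^-+E_1^+$. By the trace formula $q=\Sigma-2\mu_1$, we have $(4E+2q){\sf p}=4\sqrt{\sf R}+2\Sigma{\sf p}$. So \eqref{omega} reads
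$$\omega_n=8\sqrt{{\sf R}(E_n)}+4\pi n\Sigma .$$
Near infinity, $\sqrt{\sf R}$ is a convergent Laurent series in $p$ with leading term $p^3$. If ${\cal I}$ were finite, it would be a Laurent polynomial $f(p)$. Analytic continuation around the simple eigenvalues $E_0$ and $E_1^-$ acts on $p$ by the reflections $p\mapsto-p$ and $p\mapsto2\pi-p$. We would get $f(p(E)+2\pi j)^2={\sf R}(E)$ for all $j\in\Z$, which is impossible.

If $q(\tau,x)$ is a finite gap solution of \eqref{kdv}, so is $4q(8\tau,2x)$. Formula \eqref{omega} gives $\omega_{2n}(4q(2\,\cdot))=8\omega_n(q)$ for large $n$. Hence $c_i(4q(2\,\cdot))=2^{i+3}c_i(q)$, and by density this holds for all smooth $q$. So $1$ and the $c_i$, $i\in{\cal I}$, are eigenfunctions of one linear operator with distinct eigenvalues.
\end{proof}

For a finitely supported integer sequence $\n\ne0$, let $n_-$ be the least index in its support. The use of Vandermonde determinants below is a familiar device, see for example \cite{Ba}.

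\begin{proposition}\label{nondeg}
For every $K$ there is $L$ with the following property. For each $N$ let ${\cal F}_N$ be a finite set of pairs $(\n,c)$ with $0<|\n|\le K$ and $c\in\R$, and let $\gamma=\gamma(N)>0$. Assume that $\min_{{\cal F}_N}n_-\to\infty$ and $\gamma^{1/L}\sum_{{\cal F}_N}n_-\to0$. Then the probability $\PP_1({\cal O}_N)$ of
$${\cal O}_N:=\big\{q:\ |\n\cdot\omega^*(q)-c|\le\gamma\ \text{ for some }(\n,c)\in{\cal F}_N\big\}$$
tends to zero.
\end{proposition}
\begin{proof}
We may take $K$ to be an integer. Let $i_1<i_2<\dots$ be the elements of ${\cal I}$, and put $L:=i_K+K$ and $a_i:=\sum_kn_kk^{-i}$.

{\em The coefficients $a_i$.} Let $n_-=k_1<\dots<k_m$ be the support of $\n$, and $x_l:=k_1/k_l$. The determinant $\det(x_l^{i_s})_{l,s\le m}$ is the Vandermonde determinant times a Schur polynomial, which has nonnegative coefficients. Regard it as a function of $x=x_1$ and normalize it. This gives a polynomial
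$$f(x)=\sum_{s\le m}b_sx^{i_s}=g(x)\prod_{l\ge2}(x-x_l),$$
where $g$ has nonnegative coefficients and $g(1)=1$. Thus $\sum|b_s|\le2^K$ and $f(1)\ge(2k_1)^{-K}$. From $\sum_sb_sk_1^{i_s}a_{i_s}=n_{k_1}f(1)$ we get
\begin{equation}\label{vand}
a_*:=\max\{|a_i|:\ i\in{\cal I},\ i\le L\}\ge4^{-K}n_-^{-L}.
\end{equation}

{\em A family of curves.} Let $D\le L$ be the number of $i\in{\cal I}$ with $i\le L$, and put $c_{i_0}:=1$. By Lemma \ref{indep} and density, there are trigonometric polynomials $\chi_0,\dots,\chi_D$ with $\det(c_{i_s}(\chi_l))_{0\le s,l\le D}\ne0$. Let $\chi(t)$, $0\le t\le1$, be a polynomial curve of trigonometric polynomials passing through them. By Lemma \ref{inv}, $\det(c_{i_s}(q+\chi_l))\ne0$ for almost every $q$. Fix such a smooth $q$. The derivatives of the real analytic functions $t\mapsto c_{i_s}(q+\chi(t))$, $1\le s\le D$, are linearly independent. So their Wronskian has only finitely many zeros in $[0,1]$.

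By (B3), every $t$-derivative of $\omega_n^*(q+\chi(t))$ is bounded uniformly in $n$. Apply the interpolation inequality $\|f\|_{C^r}^2\le C\|f\|_{C^0}\|f\|_{C^{2r}}$ to the remainder of order $2L+2$ in Lemma \ref{expand}. This shows that the expansion holds in $C^{D+1}([0,1])$. By \eqref{vand}, along the curve,
$$a_*^{-1}\,\n\cdot\omega^*=\sum_{s=1}^D\frac{a_{i_s}}{a_*}\,c_{i_s}+O(1/n_-)\qquad\text{in }C^{D+1}([0,1]).$$
Let $J$ be a compact interval free of zeros of the Wronskian, and let $n_-$ be large. The left hand side is bounded in $C^{D+1}$, and at each point of $J$ one of its derivatives of order $1,\dots,D$ is bounded away from zero, uniformly in $\n$. By Pyartli's lemma \cite{Py}, such a function lies within $\delta$ of any given constant only on a subset of $J$ of measure $O(\delta^{1/D})$. Therefore
$${\rm meas}\big\{t\in J:\ |\n\cdot\omega^*(q+\chi(t))-c|\le\gamma\big\}\le C_{q,J}\,n_-\gamma^{1/L}.$$
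Finitely many intervals $J$ cover $[0,1]$ up to a set of arbitrarily small measure. Hence the measure of $\{t\in[0,1]:\ q+\chi(t)\in{\cal O}_N\}$ tends to zero for almost every $q$.

By dominated convergence, $\PP'({\cal O}_N)\to0$, where $\PP'$ is the law of $q+\chi(t)$ with $t$ independent of $q$ and uniform in $[0,1]$. Translation by a trigonometric polynomial preserves the null sets of $\PP_1$. So $\PP_1$ is absolutely continuous with respect to $\PP'$, and $\PP_1({\cal O}_N)\to0$.
\end{proof}

\end{document}
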